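\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\def\Proof{\medskip\noindent{\it Proof --- \ }}
\def\qed{\hfill\rule{2mm}{2mm}\medskip}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\begin{center}
{\LARGE\bf Unitarity of the spectral transform\\[2mm] for Toda conformal field theory}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

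\begin{abstract}
The generalised eigenfunctions of the open quantum Toda chain form a complete orthogonal system. We prove the corresponding statement for the two-dimensional field theory of which this chain is the zero-mode approximation. For every simple Lie algebra, and every coupling in the range of the probabilistic construction, the Hamiltonian of Toda conformal field theory is unitarily equivalent to that of free bosons whose momentum is restricted to an open Weyl chamber. Each momentum carries one copy of the Fock space. The primary states of this decomposition are the analytic continuations of the vertex operators of the path integral. It follows that correlation functions on the sphere factorise into an integral over the chamber, as the conformal bootstrap postulates. Such results were available in rank one, that is, for Liouville theory. The proof is a time-dependent scattering argument based on the repulsive character of the potential.
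\end{abstract}

\section*{Introduction}

Solving a quantum model with a non-compact configuration space involves two tasks. One has to construct generalised eigenfunctions, and one has to prove that they are orthogonal and complete. For the open Toda chain, the second task is the Whittaker--Plancherel theorem \cite{STS,Wa}. Kozlowski \cite{Ko} gave a proof built from the quantum inverse scattering method, with a view to models that have no group theoretic interpretation, such as discretised field theories. Unitarity has since been established for the lattice sinh-Gordon model \cite{DKM} and for the $q$-Toda chain of type $A$ \cite{SS}; see \cite{BDK} for recent work on chains with a boundary. These approaches rest on explicit multiple integral representations of the eigenfunctions. The present paper treats the continuum Toda field theory, where no such representation is available.

\subsubsection*{Toda field theory}

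Let $\mathfrak a$ be a Euclidean space of dimension $r$. Its scalar product $x\cdot y$ is extended bilinearly to $\mathfrak a_{\mathbb C}$. Fix constants $\mu_i>0$ and a basis $\gamma_1,\dots,\gamma_r$ of $\mathfrak a$ with $|\gamma_i|<2$. The Toda theory of a simple Lie algebra corresponds to $\gamma_i=\gamma e_i$, where the $e_i$ are the simple roots. If long roots have squared length $2$, our condition reads $0<\gamma<\sqrt2$, which is the range in which the path integral is constructed in \cite{CRV}. Our proofs apply to any basis.

The field on the circle is $c+\varphi(\theta)$. Here $c\in\mathfrak a$, and $\varphi$ is the $\mathfrak a$-valued Gaussian free field of zero mean. Let $\cF$ be the $L^2$ space of the law of $\varphi$. It is the Fock space of left- and right-moving oscillators, with energy operator $\bN$. It has an orthonormal basis of polynomials $\psi_k$, $k\geq 0$, with $\psi_0=1$, such that
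\[
\bN\psi_k=(n_k+\tilde n_k)\,\psi_k ,\qquad n_k,\tilde n_k\in\{0,1,2,\dots\},
\]
and such that the rotation by $\vartheta$ acts on $\psi_k$ as $e^{\ii\vartheta(n_k-\tilde n_k)}$. The Hilbert space is $\h=L^2(\mathfrak a,dc)\otimes\cF$. With $p=-\ii\nabla_c$, the Hamiltonian is formally
\[
H=H_0+\sum_{i=1}^r\mu_i\,e^{\gamma_i\cdot c}\int_0^{2\pi}\!:\!e^{\gamma_i\cdot\varphi(\theta)}\!:d\theta ,
\qquad H_0=\tfrac12|p|^2+\bN .
\]
It is defined precisely in section 1. Discarding the oscillators leaves the open Toda chain. The potential is small in the open cone
\[
\cC=\{P\in\mathfrak a:\ \gamma_i\cdot P<0\ \text{ for all } i\},
\]
which for a Lie algebra is the negative Weyl chamber. The background charge $Q$ is defined by $\gamma_i\cdot Q=2+|\gamma_i|^2/2$. Dilations are generated by $H+|Q|^2/2$, and the vertex operator $V_\alpha$ has conformal weight $\Delta_\alpha=\frac12\alpha\cdot(Q-\frac12\alpha)$.

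\subsubsection*{The spectral problem}

The bootstrap approach to Toda theory \cite{FL} assumes that $\h$ is a direct integral over the weights $Q+\ii P$, with $P$ running through one Weyl chamber. For $r=1$, the description of the states by scattering on the potential goes back to the physics literature \cite{Te}. It was proved by Guillarmou, Kupiainen, Rhodes and Vargas \cite{GKRV}. Their spectral resolution is the analytic basis of the bootstrap for Liouville theory on the sphere, on general surfaces \cite{GKRV2}, and of the work on conformal blocks in \cite{BGKRX}.

For $r\geq2$, the correlation functions have been constructed \cite{CRV}. For $\mathfrak{sl}_3$, Ward identities \cite{CH} and the Fateev--Litvinov three-point formula \cite{Ce} have been established. To the best of our knowledge, the spectral resolution has remained open for every $r\geq2$. The new difficulty is that the walls of $\cC$ extend to infinity, so that the problem is of $N$-body type. In addition, there are infinitely many channels, and the potential is singular in the oscillator variables.

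\subsubsection*{The main result of the paper}

\begin{theorem}\label{thA}
The strong limit $\Omega=\lim_{t\to+\infty}e^{\ii tH_0}e^{-\ii tH}$ exists on all of $\h$. The transform
\[
\cU F(P,k)=\int_{\mathfrak a}e^{-\ii P\cdot c}\;\E\big[\psi_k\,(\Omega F)(c,\cdot)\big]\,dc
\]
is a unitary map from $\h$ onto $L^2\big(\cC,(2\pi)^{-r}dP\big)\otimes\ell^2$. It carries $H$ into multiplication by $\frac12|P|^2+n_k+\tilde n_k$.
\end{theorem}

In particular, there are no bound states, no singular continuous spectrum, and no states travelling along the walls.

The second theorem identifies the kernel of $\cU$ with the states of the path integral. Write $(u,F)=\int\E[uF]\,dc$ for the bilinear pairing, and $\h_b=e^{b|c|}\h$ for the space with norm $\|u\|_b=\|e^{-b|c|}u\|$. Let $d(P)$ be the distance from $P$ to $\partial\cC$, and set
\[
\nu_k=2\min(n_k,\tilde n_k),\qquad
\cC_k=\Big\{P\in\cC:\ 2\nu_k\big(|P|^2-d(P)^2\big)<|P|^2d(P)^2\Big\}.
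\]
Thus $\cC_k=\cC$ for the primary state $k=0$, for all purely left- or right-moving states, and for all $k$ if $r=1$. In every case $\cC_k$ contains the $P\in\cC$ with $d(P)^2\geq2\nu_k$.

\begin{theorem}\label{thB}
For each $k$ there are an open set $D_k\subset\mathfrak a_{\mathbb C}$ and generalised eigenfunctions $\Psi_{\zeta,k}$ of $H$, holomorphic in $\zeta\in D_k$, with the following properties. They have eigenvalue $E=n_k+\tilde n_k-\frac12\zeta\cdot\zeta$ and belong to $\h_b$ for $b>|\Re\zeta|$.
\begin{itemize}
\item[i)] For real $\zeta\in D_k$, one has $\Psi_{\zeta,k}=\lim_{t\to+\infty}e^{t(E-H)}\big(e^{\zeta\cdot c}\psi_k\big)$. The set $D_0$ contains $\cC$, and for $\zeta\in\cC$ the state $\Psi_{\zeta,0}$ is the disc amplitude of $V_{Q+\zeta}(0)$.
\item[ii)] If $P\in\cC_k$ and $\eps>0$ is small, then $(\eps-\ii)P$ belongs to $D_k$ and is joined within $D_k$ to a real point.
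\item[iii)] If $F\in\h_{-\eta}$ for some $\eta>0$, then $\big(\Psi_{(\eps-\ii)P,k},F\big)\to\cU F(P,k)$ as $\eps\to0^+$, in the sense of distributions in $P\in\cC_k$.
\end{itemize}
\end{theorem}

Disc amplitudes are recalled in section 5, where we deduce the factorisation of correlation functions (theorem \ref{thC}).

The proof of theorem \ref{thA} combines three ingredients.
\begin{itemize}
\item Each wall pushes in a fixed direction, so the total force is integrable in time. This is Lavine's mechanism for repulsive potentials \cite{La}, used in the manner of Kato \cite{Kato}.
\item Walls from which the state moves away can be removed. Here we adapt tools of $N$-body scattering: the cluster wave operators of \cite{DS,SiSo}, Graf's propagation estimate \cite{Gr}, and Derezi\'nski's asymptotic velocity \cite{De}.
\item The singular potential is controlled through Nelson's hypercontractive estimate \cite{Ne}, uniformly in an ultraviolet cut-off.
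\end{itemize}
The limit in theorem \ref{thB}\,i), and the strategy of continuing it analytically up to the spectrum, come from \cite{GKRV}. For $r=1$, our argument gives a short new proof of the spectral resolution found there.

Two points are not settled here. We do not construct the action of the $W$-algebra from the path integral, so descendant contributions are not reduced to conformal blocks. Also, when $r\geq2$ and $\nu_k>0$, theorem \ref{thB} leaves out momenta close to the walls. Theorem \ref{thA} and the factorisation formula hold for all $P\in\cC$ and all $k$.

\medskip
Section 1 defines $H$ and states three bounds. Section 2 constructs the asymptotic momentum. Theorem \ref{thA} is proved in section 3 and theorem \ref{thB} in section 4. Section 5 deals with correlation functions. The technical lemmas are proved in the appendices.

\section{The Hamiltonian of Toda field theory}

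\subsection{The Feynman--Kac semigroup}

Let $B_t$ be a standard Brownian motion in $\mathfrak a$. Let $x_n(t),\tilde x_n(t)$, $n\geq1$, be stationary $\mathfrak a$-valued Ornstein--Uhlenbeck processes with covariance $e^{-n|t-t'|}\,\mathrm{Id}$. All these processes are independent. Put
\[
\varphi_t(\theta)=\sum_{n\geq1}n^{-1/2}\big(x_n(t)\cos n\theta+\tilde x_n(t)\sin n\theta\big).
\]
The transition semigroup of $\varphi_t$ is $e^{-t\bN}$. Denote by $\varphi^{(m)}$ the sum over $n\leq m$, and set
\[
Y_i^{(m)}(\varphi)=\int_0^{2\pi}\exp\Big\{\gamma_i\cdot\varphi^{(m)}(\theta)-\frac{|\gamma_i|^2}{2}\sum_{n\leq m}\frac1n\Big\}\,d\theta .
\]
We use the following facts on subcritical Gaussian multiplicative chaos \cite{Kah,BP}. Since $|\gamma_i|<2$, the measures $Y_i^{(m)}(\varphi_t)\,dt$ converge almost surely to a random measure $Z_i(dt)$ that charges every open interval. They are the conditional expectations of $Z_i$ given the first $m$ modes. In particular $\E Z_i(dt)=2\pi\,dt$.

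Write $y_i=\gamma_i\cdot c$ and $A_i(t)=e^{y_i}\int_0^te^{\gamma_i\cdot B_s}Z_i(ds)$. For $I\subset\{1,\dots,r\}$, define
\begin{equation}\label{FK}
e^{-tH_I}u\,(c,\varphi)=\E\Big[u(c+B_t,\varphi_t)\,e^{-\sum_{i\in I}\mu_iA_i(t)}\;\Big|\;\varphi_0=\varphi\Big].
\end{equation}
Replacing $Z_i$ by its approximation gives the usual Feynman--Kac semigroup of the operator $H_I^{(m)}$ associated with the closed form
\[
\cE_I=\cE_0+\sum_{i\in I}W_i,\qquad \cE_0(u)=\|H_0^{1/2}u\|^2,\qquad
W_i(u)=\mu_i\int e^{y_i}\,\E\big[Y_i^{(m)}|u(c,\cdot)|^2\big]\,dc ,
\]
taken on its maximal domain. The dependence of $\cE_I$ and $W_i$ on $m$ is left implicit.

By dominated convergence, \eqref{FK} is the strong limit of $e^{-tH_I^{(m)}}$. It is strongly continuous because $A_i(t)\to0$ as $t\to0$. It therefore defines a self-adjoint operator $H_I\geq0$, and $e^{-zH_I^{(m)}}\to e^{-zH_I}$ strongly for $\Re z\geq0$. We have $H_\emptyset=H_0$, and we put $H=H_{\{1,\dots,r\}}$. For $r=1$ this is the Hamiltonian of \cite{GKRV}, up to the constant $Q^2/2$.

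\subsection{Three bounds}

Given $I$, write $p=p_\parallel+p_\perp$, where $p_\parallel$ is the component in the span of the $\gamma_i$, $i\in I$. The operator $K_I=H_I-\frac12|p_\perp|^2$ is given by \eqref{FK} with $B$ projected onto this span. It commutes with $p_\perp$.

\begin{lemma}\label{bounds}
The following bounds hold, with constants independent of $m$.
\begin{itemize}
\item[i)] For $\sigma>0$ there are $C,\delta>0$ such that, for all $L>0$,
\[
\big\|(e^{-\sigma H_I}-e^{-\sigma H_0})\,\one_{\{y_i\leq-L\ \forall i\in I\}}\big\|\leq Ce^{-\delta L}.
\]
The same holds with $K_I$ and $\frac12|p_\parallel|^2+\bN$ in place of $H_I$ and $H_0$.
\item[ii)] For $\eps,L>0$ there is $C$ such that
$\;\|\one_{\{y_i\geq-L\}}u\|^2\leq\eps\big(\|u\|^2+\cE_0(u)\big)+C\,W_i(u)$.
\item[iii)] For all $I$ and $j$, one has
$\;\int\E\big[Y_j^{(m)}\,|(e^{-H_I^{(m)}}u)(c,\cdot)|^2\big]\,dc\leq C\|u\|^2$.
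\end{itemize}
\end{lemma}

The proof is given in appendix A.

\section{The asymptotic momentum}

\subsection{Propagation estimates}

Let $I\subset I'$, let $u,u'$ be unit vectors, and put
\[
\phi(t)=e^{-(1+\ii t)H_I}u,\qquad\psi(t)=e^{-(1+\ii t)H_{I'}}u' .
\]
All computations involving forms are made at finite $m$, with $H_I^{(m)}$ and $H_{I'}^{(m)}$ as generators. The constants will not depend on $m$, $u$ or $u'$, and we let $m\to\infty$ in the resulting inequalities. Note that $\cE_I(\phi(t))\leq1$ and $\cE_{I'}(\psi(t))\leq1$.

Let $A=A_t$ be a family of bounded operators on $L^2(\mathfrak a)$, differentiable in $t$ on the domain of $p$. Put $\mathbf DA=\partial_tA+\ii[\frac12|p|^2,A]$. If $A\psi$ lies in the domain of $\cE_I$ and $A^*\phi$ in that of $\cE_{I'}$, then
\begin{equation}\label{heis}
\frac{d}{dt}\langle\phi,A\psi\rangle=\langle\phi,(\mathbf DA)\psi\rangle
+\ii\sum_{i\in I}\big\{W_i(\phi,A\psi)-W_i(A^*\phi,\psi)\big\}-\ii\sum_{j\in I'\setminus I}W_j(A^*\phi,\psi).
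\end{equation}

The Weyl operator $T=e^{\ii(\lambda\cdot c-s\cdot p)}$ acts as the shift $u(c)\mapsto u(c-s)$, times a phase. Therefore
\begin{equation}\label{scal}
W_i(Tu)=e^{\gamma_i\cdot s}\,W_i(u),\qquad W_i(\phi,T\psi)=e^{\gamma_i\cdot s}\,W_i(T^*\phi,\psi).
\end{equation}
It follows that $\cE_I(Tu)\leq Ce^{C|s|}\big(\cE_I(u)+|\lambda|^2\|u\|^2\big)$ and
\begin{equation}\label{comm}
\big|W_i(\phi,T\psi)-W_i(T^*\phi,\psi)\big|\leq C|s|e^{C|s|}\,W_i(\phi)^{1/2}\,W_i(\psi)^{1/2}.
\end{equation}

For $t\geq1$, set $U=c/t-p$. Its components $U_a$ commute. Call an operator \emph{admissible} if it is a finite sum of terms $\chi(c/t)\,G(U)$, where $\chi\in C_c^\infty(\mathfrak a)$ or $\chi=1$, and $G$ is a polynomial times a centred Gaussian. The operator $G(U)$ is an average of the Weyl operators $e^{\ii s\cdot U}$, with a weight of Gaussian decay in $s$. Hence an admissible operator and its adjoint are bounded for each norm $(\|u\|^2+\cE_I(u))^{1/2}$, uniformly in $t$. It also satisfies \eqref{comm}, with a constant in place of $|s|e^{C|s|}$. A direct computation gives
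\begin{equation}\label{D}
\mathbf DG(U)=-\frac1t\,U\cdot\nabla G(U),\qquad
\mathbf D\chi(c/t)=-\frac1t\,\nabla\chi(c/t)\cdot U-\frac{\ii}{2t^2}\,\Delta\chi(c/t),
\end{equation}
and $\|[\chi(c/t),G(U)]\|=O(1/t)$. Put $G_a=U_a\,e^{-|U|^2/4}$.

\begin{lemma}\label{prop-est}
One has
\[
\int_0^\infty\sum_{i\in I}W_i(\phi(t))\,dt\leq C,\qquad
\int_1^\infty\sum_{a}\|G_a\phi(t)\|^2\,\frac{dt}t\leq C .
\]
\end{lemma}

\Proof Apply \eqref{heis} with $\psi=\phi$ and $A=e^{\ii s\cdot p}$, and use \eqref{scal}. Integrate in $t$ and differentiate at $s=0$. This is legitimate because translations are strongly continuous in the $W_i$-norms and $W_i(\phi)\leq1$. One obtains the momentum balance
\[
\langle\phi(t),p\,\phi(t)\rangle-\langle\phi(0),p\,\phi(0)\rangle=-\sum_{i\in I}\gamma_i\int_0^tW_i(\phi(t'))\,dt' .
\]
The left-hand side is bounded, since $\|p\phi\|^2\leq2$. Taking the scalar product with the vector $\rho$ defined by $\rho\cdot\gamma_i=1$ for all $i$ gives the first estimate.

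For the second, take $A=e^{-|U|^2/2}$. By \eqref{D}, $\mathbf DA=t^{-1}\sum_aG_a^2$. The left-hand side of \eqref{heis} is the derivative of a bounded function, and the potential terms are integrable by \eqref{comm} and the first estimate. \qed

The second estimate passes to the limit $m\to\infty$. To keep track of the first, we fix $u$ and choose a subsequence along which the measures $\sum_{i\in I}W_i(\phi(t))\,dt$ converge vaguely on $[0,\infty)$. The limit $\mathfrak m_\phi$ is a finite measure. Along this subsequence, the upper limit of the mass of $[t_1,t_2]$ is at most $\mathfrak m_\phi([t_1,t_2])$.

We shall repeatedly use the following criterion.
\begin{equation}\label{crit}
\text{If }e^{-H_I}v_t\text{ converges and }\|(1-e^{-\sigma H_I})v_t\|^2\leq C\sigma\text{ for all }\sigma>0,\text{ then }v_t\text{ converges.}
\end{equation}
Indeed, the second condition gives $\|\one_{\{H_I>R\}}v_t\|^2\leq C'/R$. That condition follows from a bound $\cE_I(v_t)\leq C$ at finite $m$, and it is preserved as $m\to\infty$.

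\subsection{Existence of the asymptotic momentum}

\begin{prop}\label{asym}
There is a vector $p^I$ of commuting self-adjoint operators, commuting with $H_I$, such that for every bounded continuous $g$, strongly as $t\to+\infty$,
\[
e^{\ii tH_I}g(p)e^{-\ii tH_I}\to g(p^I),\qquad
e^{\ii tH_I}g(c/t)e^{-\ii tH_I}\to g(p^I),\qquad
e^{\ii tH_I}g(U)e^{-\ii tH_I}\to g(0).
\]
Moreover, for $i\in I$, $L>0$ and $v\in\h$,
\begin{equation}\label{local}
\lim_{\tau\to\infty}\frac1\tau\int_0^\tau\big\|\one_{\{y_i\geq-L\}}e^{-\ii tH_I}v\big\|^2dt=0 .
\end{equation}
In particular $\gamma_i\cdot p^I\leq0$ for $i\in I$.
\end{prop}

\Proof Take $I'=I$ and $A=e^{\ii s\cdot p}$. By \eqref{heis}, \eqref{comm} and lemma \ref{prop-est}, the variation of $\langle\phi(t),A\psi(t)\rangle$ between $t_1$ and $t_2$ is at most $C\,\mathfrak m_\psi([t_1,t_2])^{1/2}$, uniformly in $u$. Thus $e^{-H_I}v_t$ converges, where $v_t=e^{\ii tH_I}A\psi(t)$. By \eqref{crit}, so does $v_t$.

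By density, $e^{\ii tH_I}e^{\ii s\cdot p}e^{-\ii tH_I}$ converges strongly. The limits form a unitary group in $s$ that commutes with $H_I$. The group is strongly continuous because $\|(e^{\ii s\cdot p}-1)\psi(t)\|\leq C|s|$. Its generator is $p^I$, and the first limit follows.

Next fix $s$ and $\tau$. For $0\leq t\leq\tau$, take $A_t=e^{\ii s\cdot(c-tp)/\tau}$. Then $\mathbf DA=0$, and $A_t$ shifts $c$ by $st/\tau$. Hence
\[
\Big|\langle\phi(\tau),A_\tau\phi(\tau)\rangle-\langle\phi(0),e^{\ii s\cdot c/\tau}\phi(0)\rangle\Big|\leq C\int_{[0,\tau]}\frac t\tau\,d\mathfrak m_\phi(t)\longrightarrow0\qquad(\tau\to\infty).
\]
Since $A_\tau$ is $e^{\ii s\cdot U}$ at time $\tau$, this shows that $(e^{\ii s\cdot U}-1)\phi(t)\to0$, which gives the third limit. The second follows from $e^{\ii s\cdot c/t}=e^{\ii s\cdot p}e^{\ii s\cdot U}\big(1+O(1/t)\big)$.

For $v=\phi(0)$, lemmas \ref{bounds}\,ii) and \ref{prop-est} bound the average in \eqref{local} by $2\eps+C_\eps/\tau$. This proves \eqref{local} on a dense set, hence for all $v$. Combined with the second limit, it shows that $g(\gamma_i\cdot p^I)=0$ whenever $g$ is supported in $(0,\infty)$. \qed

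We write $p^+$ for the asymptotic momentum of $H$. Its joint spectrum lies in $\overline\cC$.

\section{Unitarity of the $\cU$ transform}

\subsection{Removal of the distant walls}

Let $O_I=\{P:\ \gamma_j\cdot P<0\text{ for all }j\notin I\}$. In particular $O_\emptyset=\cC$.

\begin{prop}\label{cluster}
The limit $\Omega_I=\lim_{t\to+\infty}e^{\ii tH_I}e^{-\ii tH}$ exists strongly on $\one_{O_I}(p^+)\h$. It is isometric and satisfies $\Omega_I\,g(p^+)=g(p^I)\,\Omega_I$. The limit $\lim_{t\to+\infty}e^{\ii tH}e^{-\ii tH_0}$ exists strongly on $\one_\cC(p)\h$.
\end{prop}

\Proof Take $I'=\{1,\dots,r\}$ and a real $\chi\in C_c^\infty(O_I)$. Consider the admissible operator
\[
J=\big(\chi(c/t)-\nabla\chi(c/t)\cdot U\big)\,e^{-|U|^2}.
\]
By \eqref{D}, the terms linear in $U$ cancel in $\mathbf DJ$:
\[
\mathbf DJ=\frac1t\Big\{\sum_{a,a'}\partial_a\partial_{a'}\chi\;U_aU_{a'}+2\,(\chi-\nabla\chi\cdot U)\,|U|^2\Big\}e^{-|U|^2}+O(t^{-2})
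=\frac1t\sum_{a,a'}G_a\,C_{aa'}\,G_{a'}+O(t^{-2}).
\]
Here the operators $C_{aa'}$ are bounded uniformly in $t$.

On the support of $\chi(c/t)$, one has $y_j\leq-2\delta t$ for all $j\notin I$ and some $\delta>0$. Lemma \ref{bounds}\,iii) and \eqref{scal} therefore give
\begin{equation}\label{far}
W_j(J^*\phi(t))\leq Ce^{-2\delta t},\qquad j\notin I .
\end{equation}
So \eqref{heis} applies to $A=J$, and its last sum is $O(e^{-\delta t})$. We integrate, use the Cauchy--Schwarz inequality and lemma \ref{prop-est} for $\phi$, and let $m\to\infty$. This yields, uniformly in $u$,
\begin{equation}\label{cauchy}
\Big|\big[\langle\phi(t),J\psi(t)\rangle\big]_{t_1}^{t_2}\Big|\leq
C\Big(\int_{t_1}^{t_2}\sum_a\|G_a\psi(t)\|^2\frac{dt}t\Big)^{1/2}+C\,\mathfrak m_\psi([t_1,t_2])^{1/2}+\frac C{t_1}.
\end{equation}
The right-hand side tends to $0$ as $t_1\to\infty$. Since $\cE_I(J\psi)\leq C$, criterion \eqref{crit} shows that $e^{\ii tH_I}J\psi(t)$ converges.

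By proposition \ref{asym}, $J\psi(t)-e^{-\ii tH}\chi(p^+)\psi(0)\to0$. The vectors $\chi(p^+)\psi(0)$ span a dense subspace of $\one_{O_I}(p^+)\h$, so $\Omega_I$ exists. It is isometric as a strong limit of unitaries. The intertwining relation follows by taking the limit of $e^{\ii tH_I}g(p)e^{-\ii tH}$ in two ways.

For $I=\emptyset$, the first sum in \eqref{heis} is absent. We may then exchange the roles of $\phi$ and $\psi$. This gives \eqref{cauchy} uniformly in $u'$, with $G_a\phi$ in place of $G_a\psi$ and without the term $\mathfrak m_\psi$. By \eqref{far}, $\cE_{I'}(J^*\phi)\leq C$. Hence $e^{\ii tH}J^*\phi(t)$ converges. Finally, $J^*=J+O(1/t)$, so that $J^*\phi(t)-e^{-\ii tH_0}\chi(p)\phi(0)\to0$. \qed

\subsection{Absence of states on the walls}

\begin{prop}\label{walls}
One has $\one_\cC(p^+)=1$.
\end{prop}

\Proof Suppose not. Then there are $I\neq\emptyset$ and a non-zero vector on which $\gamma_i\cdot p^+=0$ for $i\in I$ and $\gamma_j\cdot p^+<0$ for $j\notin I$. Its image $v$ under $\Omega_I$ is non-zero and satisfies $p^I_\parallel v=0$. Put $v(t)=e^{-\ii tH_I}v$.

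We first show that $v$ is a sum of eigenvectors of $K_I$. By \eqref{local}, there are $t_n,L_n\to\infty$ such that $\one_{\{y_i\geq-L_n\}}v(t_n)\to0$ for all $i\in I$. Lemma \ref{bounds}\,i) gives
\[
\Big(g(K_I)-g\big(\tfrac12|p_\parallel|^2+\bN\big)\Big)v(t_n)\longrightarrow0
\]
for $g(x)=e^{-\sigma x}$. By the Stone--Weierstrass theorem, this extends to all $g\in C_0([0,\infty))$. The distribution of $p_\parallel$ in the state $v(t)$ concentrates at $0$, so that $\big(g(K_I)-g(\bN)\big)v(t_n)\to0$. If $g$ vanishes on the integers, then $g(\bN)=0$, and $\|g(K_I)v\|=\|g(K_I)v(t_n)\|\to0$. This proves the claim.

Both $H_I$ and $p_\perp$ commute with $p^I$, hence so does $K_I$. There is thus a vector $v'\neq0$ with $K_Iv'=\kappa v'$ and $p^I_\parallel v'=0$. For this vector,
\[
e^{-\ii tH_I}v'=e^{-\ii t(\kappa+|p_\perp|^2/2)}\,v' .
\]
The distribution of $p_\parallel$ in this state does not depend on $t$. Yet it concentrates at $0$ as $t\to\infty$. Hence $p_\parallel v'=0$, which is impossible for a non-zero element of $L^2(\mathfrak a)\otimes\cF$. \qed

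\noindent{\it Proof of theorem \ref{thA} --- \ } By propositions \ref{cluster} and \ref{walls}, $\Omega=\Omega_\emptyset$ is an isometry from the whole of $\h$ into $\one_\cC(p)\h$. It is onto, because the second limit in proposition \ref{cluster} is a right inverse. Its definition gives $\Omega\, e^{-\ii tH}=e^{-\ii tH_0}\Omega$. It remains to take the Fourier transform in $c$. \qed

\section{The kernel of the $\cU$ transform}

Fix $k$. Put $\nu=\nu_k$ and $\ell=|n_k-\tilde n_k|$, so that $n_k+\tilde n_k=\nu+\ell$. The operators $H$ and $H^{(m)}$ commute with rotations and with complex conjugation. We may therefore work in the subspace of spin $\pm\ell$, on which $\bN\geq\ell$. Throughout this section we subtract $\ell$ from $H$, $H_0$ and $E$. Thus
\[
E=\nu-\tfrac12\zeta\cdot\zeta=-\tfrac12\varkappa^2,\qquad\varkappa=\sqrt{\zeta\cdot\zeta-2\nu},\qquad\Re\varkappa\geq0 .
\]
We need the following bound of Combes--Thomas type \cite{CT}, proved in appendix B.

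\begin{lemma}\label{CTlemma}
For $b\in\mathbb R$, $\Re z>0$ and $\Re\varkappa>|b|$, the operator norms on $\h_b$ satisfy
\[
\|e^{-zH}\|\leq\exp\Big\{\frac{b^2|z|^2}{2\Re z}\Big\},\qquad
\|(H-E)^{-1}\|\leq\frac{2}{(\Re\varkappa)^2-b^2}.
\]
\end{lemma}

\subsection{Construction of the eigenfunctions}

Let $\Phi=e^{\zeta\cdot c}\psi_k$ and $\xi=\Re\zeta$. Then $e^{-sH_0}\Phi=e^{-sE}\Phi$. We apply H\"older's inequality in \eqref{FK}, together with $(1-e^{-x})^4\leq\min(1,x)$ and $\E A_i(1)\leq Ce^{y_i}$. For $0\leq s\leq1$, and locally uniformly in $\zeta$, this gives
\begin{equation}\label{source}
\big\|(e^{s(E-H)}\Phi-\Phi)(c,\cdot)\big\|_\cF\leq Ce^{\xi\cdot c}\min\Big(1,\sum_ie^{y_i/4}\Big)\leq C'e^{b(\xi)|c|},
\end{equation}
where
\[
b(\xi)=\max\Big(0,\ \max_{|c|=1}\big\{\xi\cdot c+\tfrac14\min\big(0,\max_i\gamma_i\cdot c\big)\big\}\Big).
\]
For $\xi\in\cC$ one has $b(\xi)<|\xi|$, since $\xi\cdot c$ reaches $|\xi|$ only at a point of $\cC$. Define
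\[
D_k=\big\{\zeta:\ \xi\in\cC,\ \Re\varkappa>b(\xi)\big\},\qquad
\Psi_{\zeta,k}=\int_0^1e^{s(E-H)}\Phi\,ds+(H-E)^{-1}\big(e^{E-H}\Phi-\Phi\big).
\]
The resolvent acts in $\h_{b'}$, where $b(\xi)<b'<\Re\varkappa$. By \eqref{source} and lemma \ref{CTlemma}, $\Psi=\Psi_{\zeta,k}$ is holomorphic on $D_k$, and
\begin{equation}\label{rem}
\|\Psi-\Phi\|_{b'}\leq C\,\big(b'-b(\xi)\big)^{-r/2}\Big(1+\frac1{(\Re\varkappa)^2-b'^2}\Big).
\end{equation}
Applying $H-E$ to the first term of $\Psi$ gives $\Phi-e^{E-H}\Phi$. Hence $(H-E)\Psi=0$ in $\h_b$ for $b>|\xi|$, and
\begin{equation}\label{key}
\Psi-e^{z(E-H)}\Phi=e^{z(E-H)}(\Psi-\Phi),\qquad\Re z>0 .
\end{equation}

\noindent{\it Proof of theorem \ref{thB}, i) and ii) --- \ } For real $\zeta\in D_k$, one has $E<-b'^2/2$. By lemma \ref{CTlemma}, the right-hand side of \eqref{key} tends to $0$ in $\h_{b'}$ as $z\to+\infty$. This is the limit in i). For $k=0$ and $\zeta\in\cC$, one has $\varkappa=|\zeta|>b(\zeta)$, so $\zeta\in D_0$. Girsanov's theorem then gives
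\begin{equation}\label{primary}
\Psi_{\zeta,0}=e^{\zeta\cdot c}\;\E\Big[\exp\Big\{-\sum_i\mu_ie^{y_i}\int_0^\infty e^{\gamma_i\cdot(B_t+\zeta t)}Z_i(dt)\Big\}\;\Big|\;\varphi_0\Big].
\end{equation}
This is the disc amplitude \eqref{amp} of $V_{Q+\zeta}(0)$.

Now let $\zeta=(\eps-\ii)P$ with $P\in\cC$. As $\eps\to0^+$, locally uniformly in $P$,
\begin{equation}\label{limits}
\frac{\Re\varkappa}{\eps}\to\frac{|P|^2}{\sqrt{|P|^2+2\nu}},\qquad
\frac{b(\eps P)}{\eps}\to\bar b(P)=\sqrt{|P|^2-d(P)^2}.
\end{equation}
For the second limit, note that only the directions $c\notin\cC$ survive in the maximum. The first limit exceeds the second exactly when $P\in\cC_k$. For such $P$, then, $\zeta\in D_k$ when $\eps$ is small.

The set $\cC_k$ is stable under dilations by factors $\geq1$. So it suffices to join $(\eps-\ii)P$ to a real point when $P$ is far out on its ray. Let $\zeta=e^{-\ii\theta}v$ with $v\in\cC$ and $0\leq\theta<\pi/2$. Then
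\[
\cos\theta\,(|v|^2-2\nu)=\Re(e^{\ii\theta}\varkappa^2)\leq\frac{(\Re\varkappa)^2}{\cos\theta},\qquad
b(v\cos\theta)\leq b(v)\cos\theta .
\]
Thus the whole arc lies in $D_k$ as soon as $|v|^2-b(v)^2>2\nu$. The function $|v|-b(v)$ is positive and non-decreasing along rays. The condition therefore holds far out on each ray, and everywhere in $\cC$ if $\nu=0$. \qed

\subsection{Boundary values on the spectrum}

{\it Proof of theorem \ref{thB}, iii) --- \ } Let $g\in C_c^\infty(\cC_k)$. By a partition of unity, we may assume that there are constants $\lambda,b_1,\delta>0$ such that, on the support of $g$,
\begin{equation}\label{choice}
b_1>\bar b(P),\qquad \tfrac12|P|^2+\nu-\lambda|P|^2+\tfrac12\lambda^2b_1^2\leq-2\delta .
\end{equation}
Indeed, near a given $P_0\in\cC_k$ one can take $\lambda=1+2\nu/|P_0|^2$, and $b_1$ slightly larger than $\bar b(P_0)$. The second inequality implies $b_1<|P|^2/\sqrt{|P|^2+2\nu}$. So \eqref{rem} and \eqref{limits} give
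\begin{equation}\label{poly}
\|\Psi-\Phi\|_{\eps b_1}\leq C\eps^{-r/2-2}\qquad\text{at }\zeta=(\eps-\ii)P .
\end{equation}

\emph{Approximation at a complex time.} Put $f(\zeta)=(\Psi,F)$ and $f_z(\zeta)=e^{zE}(\Phi,e^{-zH}F)$. The function $f_z$ is holomorphic for $|\xi|<\eta$. Given a small $\eps$, choose
\[
z=\sigma+\ii t,\qquad\sigma=\lceil K\log(1/\eps)\rceil,\qquad t=\lambda\sigma/\eps .
\]
At $\zeta=(\eps-\ii)P$, one has $E=\nu+\frac12(1-\eps^2)|P|^2+\ii\eps|P|^2$. Hence, by \eqref{choice},
\[
\Re(zE)+\frac{(\eps b_1)^2|z|^2}{2\sigma}\leq-\delta\sigma .
\]
Fix $K$ so large that $K\delta\geq r/2+3$. Then \eqref{key}, \eqref{poly} and lemma \ref{CTlemma} show that $h=f-f_z$ satisfies $|h((\eps-\ii)P)|\leq C\eps$.

We also need a rough bound for $0<\eps'\leq\eps$. We estimate $f$ by \eqref{poly}. We estimate $f_z$ by lemma \ref{CTlemma}, with $|b|$ a large fixed multiple of $\eps$, which gives $|f_z|\leq C\eps^{-r/2}e^{C\sigma}$. Thus $|h((\eps'-\ii)P)|\leq C\eps'^{-K'}$, with $C$ and $K'$ independent of $\eps$.

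\emph{Passage to the boundary.} Let $j(\eps')=\int g(P)\,h((\eps'-\ii)P)\,dP$. Since $h$ is holomorphic, the operator $(\eps'-\ii)\partial_{\eps'}$ acts on $h((\eps'-\ii)P)$ as $P\cdot\nabla_P$. We may move this derivative onto $g$. Every derivative of $j$ is therefore bounded by a constant times the supremum of $|h((\eps'-\ii)P)|$ over the support of $g$. Taylor's formula at $\eps$, to an order $M>K'+1$, shows that $j(0^+)$ exists and is $O(\eps)$. In other words,
\begin{equation}\label{bv}
\lim_{\eps'\to0^+}\int g(P)\,f((\eps'-\ii)P)\,dP=\int g(P)\,f_z(-\ii P)\,dP+O(\eps).
\end{equation}

\emph{Identification of the limit.} Put $w=\int g(P)e^{-\ii P\cdot c}\psi_k\,dP$ and $w_t=e^{\ii tH_0}w$. The integral on the right of \eqref{bv} equals $\big(e^{-\sigma H}e^{\sigma H_0}w_t,\,e^{-\ii tH}F\big)$. We have
\[
e^{-\sigma H}e^{\sigma H_0}w_t-w_t=\sum_{n=0}^{\sigma-1}e^{-nH}\big(e^{-H}-e^{-H_0}\big)\,e^{(n+1)H_0}w_t .
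\]
Each $e^{(n+1)H_0}w_t$ is a free wave packet concentrated on $t\cdot\operatorname{supp}g$. By non-stationary phase, there are $\delta',C>0$ such that its norm outside $\{y_i\leq-\delta't\ \forall i\}$ is at most $C_Me^{C\sigma}t^{-M}$, for every $M$. Inside this set we use lemma \ref{bounds}\,i). Since $e^{C\sigma}$ grows only as a power of $t$, the sum tends to $0$ as $\eps\to0$. The right-hand side of \eqref{bv} thus has the same limit as
\[
(w_t,e^{-\ii tH}F)=(w,e^{\ii tH_0}e^{-\ii tH}F)\longrightarrow(w,\Omega F)=\int g(P)\,\cU F(P,k)\,dP .
\]
This proves iii). \qed

\section{Factorisation of the correlation functions}

The field $X(e^{-t+\ii\theta})=B_t+\varphi_t(\theta)$ is the free field on the unit disc $\mathbb D$, with covariance $-\log|z-z'|$. Let $M_i$ be the multiplicative chaos of $\gamma_i\cdot X$. Its image under $t=-\log|z|$ is $e^{\gamma_i\cdot(B_t-Qt)}Z_i(dt)$. The vertex operator is
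\[
V_\alpha(z)=\lim_{\eps\to0}\eps^{|\alpha|^2/2}e^{\alpha\cdot(c+X_\eps(z))},
\]
where $X_\eps$ is the circle average. Given distinct points $z_l\in\mathbb D$ and weights $\alpha_l\in Q+\cC$, the disc amplitude is
\begin{equation}\label{amp}
F_{\mathbf z}(c,\varphi)=e^{-Q\cdot c}\;\E\Big[\prod_lV_{\alpha_l}(z_l)\;e^{-\sum_i\mu_ie^{y_i}M_i(\mathbb D)}\;\Big|\;\varphi_0=\varphi\Big].
\end{equation}
As usual, the limit defining $V_\alpha$ is taken outside the expectation. Write $\mathbb G$ for the Dirichlet Green function of $\mathbb D$, and $\mathsf P\varphi$ for the harmonic extension of $\varphi$. By Girsanov's theorem, \eqref{amp} is a positive constant times
\begin{equation}\label{amp2}
e^{(\sum_l\alpha_l-Q)\cdot c}\;e^{\sum_l\alpha_l\cdot\mathsf P\varphi(z_l)}\;
\E\Big[\exp\Big\{-\sum_i\mu_ie^{y_i}\!\int_{\mathbb D}e^{\sum_l(\gamma_i\cdot\alpha_l)\mathbb G(x,z_l)}M_i(d^2x)\Big\}\,\Big|\,\varphi_0=\varphi\Big].
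\end{equation}
For a single insertion at $0$, this is \eqref{primary}.

Equip the sphere with the metric obtained by gluing two flat unit discs. Given $\varphi_0$, the fields in the two discs are independent copies of $X$. In this metric, the correlation functions of \cite{CRV} are therefore, up to an overall normalisation,
\begin{equation}\label{glue}
\Big\langle\prod_lV_{\alpha_l}(z_l)\prod_{l}V_{\alpha'_{l}}(1/\bar z'_{l})\Big\rangle_{\mathbb S^2}=\big(F_{\mathbf z},F'_{\mathbf z'}\big),
\end{equation}
where $F'_{\mathbf z'}$ is the amplitude with weights $\alpha'_l$.

\begin{theorem}\label{thC}
Assume that $\sum_l\alpha_l-Q$ and $\sum_l\alpha'_l-Q$ are linear combinations of the $\gamma_i$ with positive coefficients. Put $C_k=\cU F_{\mathbf z}(\cdot,k)$ and $C'_k=\cU F'_{\mathbf z'}(\cdot,k)$. Then, for $0<q\leq1$,
\[
\Big\langle\prod_lV_{\alpha_l}(qz_l)\prod_{l}V_{\alpha'_{l}}(1/\bar z'_{l})\Big\rangle_{\mathbb S^2}
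=q^{-2\sum_l\Delta_{\alpha_l}}\int_\cC\frac{dP}{(2\pi)^r}\sum_kq^{\,2\Delta_{Q+\ii P}+n_k+\tilde n_k}\;C_k(P)\,\overline{C'_k(P)},
\]
and the right-hand side converges absolutely. The function
\[
\alpha\longmapsto\Big\langle V_\alpha(\infty)\prod_lV_{\alpha_l}(z_l)\Big\rangle_{\mathbb S^2},
\]
defined for real $\alpha\in Q+\cC$ close to $Q$, has an analytic continuation whose distributional boundary value at $\alpha=Q-\ii P$, $P\in\cC$, is $C_0(P)$.
\end{theorem}

With two insertions in each disc, this is the bootstrap decomposition of the four-point function. Its primary term involves the three-point functions continued to the spectrum.

\Proof In \eqref{amp2}, restrict the integrals to a closed ball in $\mathbb D$ that avoids the $z_l$. The chaos mass of a ball has negative moments of all orders \cite{BP}, and $e^{\alpha\cdot\mathsf P\varphi(z)}$ has all moments. H\"older's inequality then gives, for every $R>0$,
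\[
\|F_{\mathbf z}(c,\cdot)\|_\cF\leq C_R\;e^{(\sum_l\alpha_l-Q)\cdot c}\prod_i\min\big(1,e^{-Ry_i}\big).
\]
By assumption, the exponent is $\sum_is_iy_i$ with all $s_i>0$. Hence $F_{\mathbf z}\in\h_{-\eta}$ for some $\eta>0$. The same holds for $F'_{\mathbf z'}$.

Apply \eqref{FK} to $F_{\mathbf z}$. The factor $e^{-Q\cdot B_t}$ gives $B$ the drift $-Q$, at the cost of a factor $e^{t|Q|^2/2}$. By the Markov property at time $t$, the inner disc then has zero mode $c+B_t-Qt$ and coordinate $e^tz$. In these variables, $V_\alpha$ is multiplied by $e^{t|\alpha|^2/2-t\alpha\cdot Q}=e^{-2t\Delta_\alpha}$. With $q=e^{-t}$, this gives
\[
q^{H+|Q|^2/2}F_{\mathbf z}=q^{2\sum_l\Delta_{\alpha_l}}F_{q\mathbf z}.
\]
The amplitudes are real, and $2\Delta_{Q+\ii P}=\frac12(|Q|^2+|P|^2)$. The factorisation formula now follows from \eqref{glue} and theorem \ref{thA}. It converges absolutely by the Cauchy--Schwarz inequality.

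By \eqref{primary} and \eqref{glue}, the correlation function with an insertion $V_{Q+\zeta}(\infty)$ equals $(\Psi_{\zeta,0},F_{\mathbf z})$. This pairing is holomorphic on $D_0\cap\{|\Re\zeta|<\eta\}$. That set contains all points $e^{-\ii\theta}v$ with $v\in\cC$, $0\leq\theta<\pi/2$ and $|v|\cos\theta<\eta$. These points join the small real $\zeta\in\cC$ to every $(\eps-\ii)P$ with $\eps$ small. Theorem \ref{thB}\,iii) applies with $\cC_0=\cC$. \qed

\section*{Conclusion}

We have obtained the spectral resolution of Toda conformal field theory in every rank and throughout the subcritical range of couplings. The completeness proof uses only the positivity of the potentials, their behaviour under translations of the zero mode, and hypercontractivity. It needs neither explicit eigenfunctions nor higher conserved charges. With the oscillators removed, the same argument gives the scattering form of the completeness theorem for the open Toda chain.

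Integrability enters at the next stage. The higher-spin Ward identities should identify each fibre of theorem \ref{thA} with a module over the $W$-algebra. One expects them also to extend theorem \ref{thB} to all descendants near the walls. These questions are left open.

\appendix

\section{Proof of lemma \ref{bounds}}

Nelson's theorem \cite{Ne} states that $e^{-\sigma\bN}$ is a contraction from $L^{\varrho}$ to $L^{\varrho'}$ whenever $1<\varrho\leq\varrho'$ and $e^{-2\sigma}\leq(\varrho-1)/(\varrho'-1)$. Put $q=2/(1-e^{-\sigma})>2$, and let $q^*$ be the conjugate exponent. Applying the theorem to $|f|^{q^*}$ and $|g|^{q^*}$, with $\varrho=1+e^{-\sigma}$ and $\varrho'$ conjugate to $\varrho$, gives
\[
\|f(\varphi_0)\,g(\varphi_\sigma)\|_{L^{q^*}}\leq\|f\|_\cF\,\|g\|_\cF .
\]
Let $\Theta(c)$ be a function of $c$ and of the paths, and put $T_\Theta u=\E[u(c+B_\sigma,\varphi_\sigma)\Theta(c)\,|\,\varphi_0]$. We use H\"older's inequality in the oscillator variables, and then the Cauchy--Schwarz inequality in $B$:
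\[
|\langle u',T_\Theta u\rangle|\leq\int\|u'(c)\|_\cF\,\big(\E\|u(c+B_\sigma)\|_\cF^2\big)^{1/2}\,\|\Theta(c)\|_{L^q}\,dc .
\]
Consequently,
\begin{equation}\label{path}
\|T_\Theta\|\leq\sup_c\|\Theta(c)\|_{L^q}.
\end{equation}
The same proof applies when $B$ is projected onto a subspace.

\smallskip
i) Take $\Theta=\one_{\{y_i\leq-L\ \forall i\in I\}}\big(1-e^{-\sum_{i\in I}\mu_iA_i(\sigma)}\big)$. Since $\E A_i(\sigma)\leq Ce^{y_i}$, we have $\E\Theta^q\leq Ce^{-L}$. The claim follows from \eqref{path} by taking adjoints.

\smallskip
ii) Let $H'$ be the operator associated with the form $\cE_0+\kappa W_i$, and let $a>0$ be the value of $A_i(\sigma)$ at $c=0$. Its approximation is a conditional expectation of $a$. So \eqref{path} and Jensen's inequality give, for all $m$,
\[
\big\|\one_{\{y_i\geq-L\}}e^{-\sigma H'}\big\|\leq\big\|\exp\{-\kappa\mu_ie^{-L}a\}\big\|_{L^q}.
\]
The right-hand side tends to $0$ as $\kappa\to\infty$. On the other hand, $\|(1-e^{-\sigma H'})u\|^2\leq\sigma\cE_0(u)+\sigma\kappa W_i(u)$. It suffices to take $\sigma=\eps/2$ and then $\kappa$ large.

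\smallskip
iii) By \eqref{FK}, $|e^{-H_I^{(m)}}u|\leq e^{-\bN}e^{-|p|^2/2}|u|$. It is thus enough to prove that
\[
\E\big[Y_j^{(m)}\,(e^{-\bN}f)^2\big]\leq C\|f\|_\cF^2\qquad\text{for }f\geq0 .
\]
By the Cameron--Martin formula, the left-hand side equals $\int_0^{2\pi}\E\big[(e^{-\bN}f)^2(\varphi+h_\theta)\big]d\theta$. Here $h_\theta$ shifts $(x_n,\tilde x_n)$ by $n^{-1/2}(\gamma_j\cos n\theta,\gamma_j\sin n\theta)$ for $n\leq m$.

Mehler's formula gives $(e^{-\bN}f)(\cdot+h_\theta)=e^{-\bN}\big[f(\cdot+h'_\theta)\big]$, where the $n$-th mode of $h'_\theta$ carries an extra factor $e^{-n}$. The Cameron--Martin norm of $h'_\theta$ is bounded uniformly in $m$ and $\theta$. By H\"older's inequality, $\|f(\cdot+h'_\theta)\|_{L^\varrho}\leq C\|f\|_\cF$ for $\varrho=1+e^{-2}$. Finally, $e^{-\bN}$ is a contraction from $L^\varrho$ to $L^2$. \qed

\section{Proof of lemma \ref{CTlemma}}

We work at finite $m$. Let $h(c)$ be bounded, with $|\nabla h|\leq|b|$. For $|\theta|<\pi/2$, put $w(s)=e^h\exp\{-se^{\ii\theta}H\}u$. On the subspace considered, $\bN-\ell$ and the potentials are non-negative, and they commute with $e^{h}$. Hence
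\[
\frac d{ds}\|w\|^2\leq-\cos\theta\,\|\nabla w\|^2+b^2\cos\theta\,\|w\|^2+2|b\sin\theta|\,\|w\|\,\|\nabla w\|\leq\frac{b^2}{\cos\theta}\|w\|^2 .
\]
Integrate, let $m\to\infty$, and let $h$ tend to $-b|c|$. This gives the first bound.

For the second, write $(H-E)^{-1}=\int e^{z(E-H)}dz$ along the ray $z=s\,\bar\varkappa/|\varkappa|$, $s>0$. By the first bound, the integrand has norm at most
\[
\exp\Big\{-\frac{s\,|\varkappa|}{2\Re\varkappa}\big((\Re\varkappa)^2-b^2\big)\Big\}.
\]
Since $\Re\varkappa\leq|\varkappa|$, integration in $s$ gives the claim. \qed

\end{document}
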